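# Tight Bounds for Vertex Fault-Tolerant Emulators and Edge Fault-Tolerant Spanners

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k\ge3$, we show that every weighted $n$-vertex graph has an $f$-vertex fault-tolerant $(2k-1)$-emulator with
$$O\big(f^{\frac12-\frac1{2k}}n^{1+1/k}+fn\big)$$
edges, computable in deterministic polynomial time. This matches the known lower bound, which assumes the Erdős girth conjecture, up to a constant factor. For even $k$ it improves the bound of Bodwin, Dinitz and Nazari by a polynomial factor in $f$. For all $k\geq 3$ it removes their polylogarithmic factors and reduces the dependence on $k$ from exponential to polynomial. We prove the same bound for edge fault-tolerant spanners, which disproves a conjecture of Bodwin, Dinitz and Robelle for every even $k\ge4$.

## 1. Introduction

Let $G=(V,E,w)$ be a simple $n$-vertex graph with nonnegative edge weights, and let $H$ be any graph on $V$. After a set $F\subseteq V$ fails, each edge $st$ of $H-F$ is given the weight $\operatorname{dist}_{G-F}(s,t)$. Following Bodwin, Dinitz and Nazari [BDN22], we call $H$ an *$f$-vertex fault-tolerant ($f$-VFT) $(2k-1)$-emulator* if
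$$\operatorname{dist}_{H-F}(u,v)\le(2k-1)\operatorname{dist}_{G-F}(u,v)$$
for all $|F|\le f$ and $u,v\notin F$. The inequality $\operatorname{dist}_{H-F}\ge \operatorname{dist}_{G-F}$ is automatic.

A subgraph of $G$ that satisfies this condition with its original weights is an *$f$-VFT spanner*. If $F$ ranges over edge sets instead, it is an *$f$-edge fault-tolerant ($f$-EFT) spanner*. Throughout,
$$\alpha=\frac12-\frac1{2k}.$$

### Previous results

To our knowledge, the following are the best previous bounds for $k\ge3$; see also [BDN23, Table 1]. The notation $\widetilde O_k$ hides factors polylogarithmic in $n$ and exponential in $k$.

| | VFT emulators | EFT spanners |
|---|---|---|
| Upper bound, $k$ odd | $\widetilde O_k(f^{\alpha}n^{1+1/k}+fn)$ [BDN22] | $O(k^2f^{\alpha}n^{1+1/k}+kfn)$ [BDR22] |
| Upper bound, $k$ even | $\widetilde O_k(f^{1/2}n^{1+1/k}+fn)$ [BDN22] | $O(k^2f^{1/2}n^{1+1/k}+kfn)$ [BDR22] |
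| Lower bound | $\Omega(k^{-1}f^{\alpha}n^{1+1/k}+fn)$ [BDN22] | $\Omega(f^{\alpha}n^{1+1/k}+fn)$ [BDPW18, BDR22] |

The first term in each lower bound assumes the Erdős girth conjecture, which is known for $k\in\{1,2,3,5\}$. The $\Omega(fn)$ term is unconditional.

The emulator construction of [BDN22] is randomized. The polynomial-time version of the EFT construction has factors $k^{5/2}$ and $k^2$ in place of $k^2$ and $k$. For $k=2$, both problems have the answer $\Theta(f^{1/2}n^{3/2})$ [BDPW18, BDN22].

The even case is the main open question of [BDR22]. That paper conjectures that EFT spanners need $\Omega(f^{1/2}n^{1+1/k})$ edges for every even $k$.

### New results

The implied constants in both theorems are absolute.

**Theorem 1.** *Let $k\ge3$ and $1\le f\le n$. Every weighted $n$-vertex graph has an $f$-VFT $(2k-1)$-emulator with*
$$O\big(k^2f^{\alpha}n^{1+1/k}+k^3fn\big)$$
*edges. It can be computed in deterministic polynomial time.*

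**Theorem 2.** *Let $k\ge3$ and $1\le f\le n$. Every weighted $n$-vertex graph has an $f$-EFT $(2k-1)$-spanner with*
$$O\big(k^{3/2}f^{\alpha}n^{1+1/k}+kfn\big)$$
*edges. One with $O(k^2f^{\alpha}n^{1+1/k}+k^2fn)$ edges can be computed in deterministic polynomial time.*

Under the girth conjecture, both problems therefore have the answer $\Theta(f^\alpha n^{1+1/k}+fn)$ for every fixed $k\ge3$ and all $f\le n$. Tightness is unconditional when $k\in\{3,5\}$. It is also unconditional when $f\ge n^{2/(k+1)}$, where the answer is $\Theta(fn)$.

For example, at stretch $7$ the emulator bound improves from $\widetilde O(f^{1/2}n^{5/4}+fn)$ to $O(f^{3/8}n^{5/4}+fn)$. Taking $f=\lfloor n^{1/k}\rfloor$ in Theorem 2 disproves the conjecture of [BDR22], unconditionally, for every even $k\ge4$. We do not claim that our powers of $k$ are optimal.

### Ideas and credits

Suppose that, for each pair $s,t$, only about $f$ edges can be the heaviest edge of a short $s$–$t$ path. The method of [BDR22] counts paths whose edges alternate between light and heavy, splitting each recursively at its heaviest edge. This costs a factor $f$ for every two internal vertices. For even $k$, one internal vertex is left over, and it costs another full factor $f$.

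We show that the leftover vertex need only cost about $\sqrt f$. The bound on 3-paths yields a family of *special* 2-paths, about $\sqrt f$ per pair of endpoints, such that almost every middle-heavy 3-path contains one. We then count paths that end in a special 2-path (Section 3).

Two further ingredients remove the logarithmic and exponential factors for emulators. Section 4 reduces the number of edges that need attention to $O(kf^kn^{1+1/k})$. Section 5 builds a fractional emulator, using both additive and multiplicative updates, and rounds it with constant loss.

We borrow several tools:

- alternating paths and their peeling argument, from [BDR22];
- local paths and the shortcutting of paths by emulator edges, from [BDN22];
- random vertex sampling followed by cleaning, from [BP19];
- the greedy path test, from [DR20].

Our multiplicative update is inspired by online set cover [AAABN09], and our use of centers by the clustering in [BS07, Par22].

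## 2. Preliminaries

Fix a linear order $\prec$ on $E$ in which weights are nondecreasing. The words *earlier* and *later* refer to this order. The *top* of a path or cycle is its latest edge. The *length* $|\pi|$ of a walk $\pi$ is its number of edges. We identify graphs with their edge sets.

A graph $H$ *protects* an edge $e=uv\in E$ if
$$\operatorname{dist}_{H-F}(u,v)\le(2k-1)w(e)$$
for all $F\subseteq V\setminus\{u,v\}$ with $|F|\le f$. This holds if $e\in H$, and it is preserved when edges are added to $H$. A graph that protects every edge of $G$ is an $f$-VFT $(2k-1)$-emulator, as one sees by summing along a shortest path in $G-F$.

**Lemma 3 (path test [DR20]).** *Let $e=uv$, and let $J\subseteq E$ consist of edges earlier than $e$. In polynomial time, one can either certify that $J$ protects $e$, or find $F\subseteq V\setminus\{u,v\}$ with $|F|\le(2k-2)f$ that meets every $u$–$v$ walk in $J$ of length at most $2k-1$.*

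*Proof.* Greedily collect internally disjoint $u$–$v$ paths of length at most $2k-1$, using breadth-first search. If we find $f+1$ of them, one survives any $f$ faults, and it has weight at most $(2k-1)w(e)$. Otherwise, return the internal vertices of the paths found. ∎

## 3. An extremal lemma

Let $K$ be a simple edge-ordered graph and let $b$ be a positive integer. The *split graph* $\widehat K$ replaces each vertex $v$ by $\lceil\deg(v)/b\rceil$ *copies*. The $i$-th earliest edge at $v$ is attached to copy number $\lceil i/b\rceil$.

Thus $\widehat K$ has maximum degree at most $b$, and we identify its edges with those of $K$. Adding later edges to $K$ does not change how the earlier edges are attached.

A *local path* is a path in $\widehat K$ whose vertices are copies of distinct vertices of $K$. It *avoids* a vertex set $F$ if it contains no copy of a vertex in $F$.

**Lemma 4.** *Let $k\ge3$, and let $b,g,T$ be positive integers. Let $K$ be a simple edge-ordered graph with $n$ vertices and $m=nb$ edges. Suppose that each edge $e$ has a set $F_e$ of at most $g$ vertices, containing neither end of $e$. Suppose also that each unordered pair of distinct vertices $s,t$ has a list $\Lambda(s,t)$ of at most $T$ edges.*

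*Consider a local path of length between $1$ and $k$, with top $e$, joining a copy of $s$ to a copy of $t$. Call it **listed** if $e\in\Lambda(s,t)$. Call it **exceptional** if it avoids $F_e$ and is not listed. Assume:*

- **(H1)** *Every cycle of $K$ with length at most $k$ and top $e$ meets $F_e$.*
- **(H2)** $\displaystyle\sum_{\pi\text{ exceptional}}b^{1-|\pi|}\le(8k)^{-k}m$, *where the sum is over undirected paths.*

*Then*
$$b\le\max\{64kg,\ 700\,k\,T^\alpha n^{1/k}\}.$$

*Proof.* Assume $b>64kg$, and set
$$p=\frac{8k}{b},\qquad \varepsilon=\frac1{512k^2},\qquad \rho=\sqrt{2T}.$$
Then $pg<1/8$. The graph $\widehat K$ has at most $n+2m/b=3n$ vertices.

**Step 1: special 2-paths.** Call a local 3-path *peaked* if its middle edge is its top. We construct a family of undirected local 2-paths, called *special*, with two properties:

- **(S1)** Any two copies are joined by at most $4\rho/\varepsilon$ special 2-paths.
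- **(S2)** At most $\varepsilon mb^2$ listed peaked 3-paths contain no special 2-path. We call these 3-paths *bad*.

Fix an ordered pair $(s,t)$ of copies. A directed listed peaked path $(s,u,v,t)$ is determined by its top and the direction of that edge. So there are at most $2T=\rho^2$ such paths.

Call $v$ *crowded for $(s,t)$* if it is the third vertex of more than $\rho$ of these paths. At most $\rho$ copies are crowded for $(s,t)$. Charge each such path $(s,u,v,t)$ to its prefix $(s,u,v)$ if $v$ is not crowded, and to its suffix $(u,v,t)$ otherwise.

Now fix an ordered pair $(y,z)$ of copies.

- Prefixes of the form $(y,\cdot,z)$ receive at most $b\rho$ charges in total. There are at most $b$ choices of the neighbor $t$ of $z$. Since $z$ is not crowded for $(y,t)$, there are then at most $\rho$ choices of the remaining vertex.
- Suffixes of the form $(y,\cdot,z)$ receive at most $b\rho$ charges in total. There are at most $b$ choices of the neighbor $s$ of $y$. The remaining vertex must be crowded for $(s,z)$, so there are at most $\rho$ choices for it.

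Hence the undirected 2-paths between two given copies receive at most $4b\rho$ charges in total. Declare a 2-path special if it receives at least $\varepsilon b$ charges. This gives (S1).

There are at most $mb$ undirected 2-paths in $\widehat K$, and every bad path is charged to a nonspecial one. This gives (S2).

**Step 2: an upper bound on zigzags.** A directed local path with edges $e_1,\dots,e_j$, where $1\le j\le k$, is a *zigzag* if:

1. all its subpaths of positive length are listed;
2. $e_{i-1}\prec e_i\succ e_{i+1}$ for every even $i<j$;
3. when $j$ is even, $(e_{j-1},e_j)$ is special;
4. when $j$ is even and $j\ge4$, also $e_{j-2}\succ e_j$.

Let $Z_j$ be the maximum number of zigzags of length $j$ from one given copy to another. We have $Z_1\le1$ because $K$ is simple, and $Z_2\le4\rho/\varepsilon$ by (S1).

For $j\ge3$, conditions 2 and 4 force the top to lie at an even position $i<j$. Deleting it leaves a zigzag of length $i-1$ and a zigzag of length $j-i$. Given the ends of the path, there are at most $2T$ choices for the directed top. So for $h\ge1$ and $\sigma\in\{1,2\}$,
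$$Z_{2h+\sigma}\le2T\sum_{a=0}^{h-1}Z_{2a+1}\,Z_{2(h-1-a)+\sigma}.$$

The Catalan numbers satisfy $C_0=1$, $C_h=\sum_{a=0}^{h-1}C_aC_{h-1-a}$, and $C_h\le4^h$. Induction gives
$$Z_{2h+1}\le C_h(2T)^h,\qquad Z_{2h+2}\le\frac{4\rho}{\varepsilon}\,C_h(2T)^h.$$
Since $4\rho/\varepsilon=2048k^2\sqrt{2T}$, for either parity of $k$ we obtain
$$Z_k\le2048k^2(8T)^{(k-1)/2}.\tag{1}$$

**Step 3: sampling and cleaning.** Sample each vertex of $K$ independently with probability $p$. Say that an edge or path *survives* if all its vertices are sampled. Starting with the surviving edges, delete:

- every edge $e$ for which $F_e$ contains a sampled vertex;
- the top of every surviving exceptional path;
- the top of every surviving bad path.

Let $K'$ be the remaining edge set, viewed as a subgraph of $\widehat K$. A local path of length $j$ survives with probability $p^{j+1}$. By (H2) and (S2), the expected numbers of deletions of the three types are at most
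$$p^3gm,\qquad p^2(8k)^{k-1}(8k)^{-k}m,\qquad p^4\varepsilon mb^2.$$
Each of these is at most $p^2m/8$.

Let $N$ be the number of copies of sampled vertices, so that $\mathbb E N\le3pn$. Since $p^2m=8kpn$,
$$\mathbb E\big[\,|K'|-kN\,\big]\ge5kpn-3kpn=2kpn.\tag{2}$$

The cleaned graph has three properties.

- **(a)** Every walk in $K'$ of length at most $k$ whose consecutive edges are distinct is a local path. Indeed, by (H1) and the first deletion rule, the edges of $K'$ form no cycle of length at most $k$ in $K$.
- **(b)** Every local path in $K'$ of length between $1$ and $k$ is listed. Indeed, it avoids the set $F_e$ of its top, and it is not exceptional.
- **(c)** Every peaked 3-path in $K'$ contains a special 2-path. Indeed, it is listed and is not bad.

**Step 4: a lower bound on zigzags.** We claim that every $J\subseteq K'$ with $|J|>kN$ contains a zigzag of length $k$.

Set $J_0=J$. To obtain $J_i$, let each nonisolated copy mark its earliest incident edge in $J_{i-1}$ if $i$ is odd, and its latest one if $i$ is even. Then delete all marked edges. Thus $|J_i|\ge|J|-iN$.

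Every edge of $J_i$, in either direction, is the last edge of a walk in $J$ of length $i+1$ satisfying
$$e_1\prec e_2\succ e_3\prec\cdots.\tag{3}$$
This follows by induction on $i$: precede the given edge by the edge that its initial vertex marked in round $i$.

If $k$ is odd, apply this to any edge of $J_{k-1}$. By (a) and (b), the resulting walk is a zigzag.

If $k$ is even, then $|J_{k-3}|>3N$. So some edge $uv\in J_{k-3}$ is neither the earliest nor the latest edge of $J_{k-3}$ at either of its ends. Choose edges $su,vt\in J_{k-3}$ earlier than $uv$. By (a), $(s,u,v,t)$ is a peaked 3-path. By (c) and symmetry, we may assume that $(s,u,v)$ is special.

Choose $zv\in J_{k-3}$ later than $uv$. Take a walk of the form (3) and of length $k-2$ that ends by traversing $z\to v$. Append $v\to u\to s$. We have $zv\succ vu\succ us$, and the last two edges form a special 2-path. By (a) and (b), this walk is a zigzag. The claim follows.

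By repeatedly finding a zigzag and deleting one of its edges, we see that $K'$ contains at least $|K'|-kN$ zigzags of length $k$.

**Step 5: comparison.** There are at most $(3n)^2Z_k$ zigzags of length $k$ in $\widehat K$, and each survives with probability $p^{k+1}$. By (1), (2) and Step 4,
$$2kpn\le p^{k+1}\cdot9n^2\cdot2048k^2(8T)^{(k-1)/2}.$$
Hence $p^{-k}\le9216\,kn\,(8T)^{(k-1)/2}$. For $k\ge3$ this gives
$$b=\frac{8k}{p}\le8\sqrt8\,(9216k)^{1/k}\,k\,T^\alpha n^{1/k}\le700\,k\,T^\alpha n^{1/k}.\qquad∎$$

## 4. Protecting all but a few edges

**Lemma 5.** *In deterministic polynomial time, one can find $H_0,R\subseteq E$ such that $H_0$ protects every edge outside $R$, and*
$$|H_0|=O(kn^{1+1/k}+kfn),\qquad |R|\le96\,kf^kn^{1+1/k}.$$

*Proof.* Set $r=24kf$ and $q=1/\lceil f^{k-1}n^{1/k}\rceil$.

**Choosing centers.** Given $C\subseteq V$, let each vertex scan its incident edges in order. It stops once it has seen $r$ edges leading to $C$, or when its edges run out. Let $W$ be the sum, over all vertices, of the number of edges scanned.

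If each vertex belongs to $C$ independently with probability $q$, then $\mathbb E|C|=qn$ and $\mathbb EW\le nr/q$. The $i$-th edge at a vertex is scanned exactly when fewer than $r$ of its first $i-1$ neighbors lie in $C$. So conditional expectations of $W$ can be computed in polynomial time. The method of conditional expectations, applied to $|C|/(qn)+qW/(nr)$, finds $C$ with
$$|C|\le2qn\le2\,(n^{1/k}/f)^{k-1},\qquad W\le2nr/q\le96\,kf^kn^{1+1/k}.$$

Let $R$ be the set of scanned edges, so that $|R|\le W$. The *anchors* of $v$ are the vertices of $C$ seen in its scan. Let $S$ consist of the edges from each vertex to its anchors, so that $|S|\le rn$.

If $v$ is incident to an edge $e\notin R$, then $v$ has $r$ anchors, and its edges to them are all earlier than $e$.

**The construction.** Start with $A=\emptyset$ and process $E\setminus R$ in order. For each $e$, run the path test on the edges of $S\cup A$ earlier than $e$. If the test returns a set $F_e$, add $e$ to $A$. Then $H_0=S\cup A$ protects $E\setminus R$. It remains to bound $|A|$.

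**The size of $A$.** Sample each vertex independently with probability $p=1/(8kf)$. Let $A'$ consist of the edges $e=uv\in A$ for which:

- $u$ and $v$ are sampled;
- no vertex of $F_e$ is sampled;
- each of $u,v$ has a sampled anchor.

Conditional on the first requirement, the probability that one of the others fails is at most
$$2kfp+2(1-p)^r\le\tfrac14+2\exp(-3)<\tfrac12.$$
Thus $\mathbb E|A'|\ge p^2|A|/2$.

By the defining property of $F_e$, the ends of an edge $e\in A'$ cannot be joined by a walk that has at most $2k-1$ edges, uses only edges of $S\cup A$ earlier than $e$, and visits only sampled vertices. In particular, $A'$ has no cycle of length at most $2k$.

Assign a sampled anchor $c(y)$ to each nonisolated vertex $y$ of $A'$. Suppose that distinct vertices $y,z$ are joined by a path $P$ in $A'$ of length at most $2k-2$, and let $e$ be its top. If $c(y)=c(z)$, then $P-e$ and the two anchor edges form a walk of the kind just excluded. So $c(y)\ne c(z)$.

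Let $\delta=1+|C|^{1/(k-1)}\le1+2n^{1/k}/f$. Suppose that $A'$ has a nonempty subgraph of minimum degree greater than $\delta$. By the girth bound, more than $(\delta-1)^{k-1}=|C|$ vertices lie within $k-1$ steps of any vertex of this subgraph. These vertices have pairwise distinct assigned anchors, which is impossible.

Hence $|A'|$ is at most $\delta$ times the number of sampled vertices. Taking expectations gives
$$|A|\le2\delta n/p=O(kfn+kn^{1+1/k}).\qquad∎$$

## 5. The emulator: proof of Theorem 1

Dinitz and Robelle [DR20] give a deterministic polynomial-time construction of an $f$-VFT $(2k-1)$-spanner with $O(kf^{1-1/k}n^{1+1/k})$ edges. Such a spanner is also an emulator. If $f<k^2$, then $f^{1-1/k}=f^{2\alpha}\le kf^\alpha$, and Theorem 1 follows. We therefore assume $k^2\le f\le n$.

Set
$$g=2k^2f,\qquad L=\big\lceil\log_2\big(3k^2(8k)^k\big)\big\rceil,\qquad T=Lf.$$
Let $b$ be the least integer exceeding $\max\{64kg,\ 700kT^\alpha n^{1/k}\}$. Since $L=O(k\log k)$ and $\alpha<1/2$,
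$$nb=O(k^2f^\alpha n^{1+1/k}+k^3fn).\tag{4}$$

Apply Lemma 5. Then $|H_0|=O(nb)$ and $|R|\le f^knb$. We will protect $R$ using $O(nb)$ further edges.

### 5.1 Witnesses

We build a graph $K\subseteq R$ in edge order. Write $K_{\prec e}$ for its edges earlier than $e$.

A *witness* for $e=uv$ is a pair $(P,Q)$ of walks in $K_{\prec e}$, possibly of length zero, such that $P$ goes from $u$ to some vertex $s$, $Q$ goes from $v$ to some vertex $t\ne s$, and
$$|P|+|Q|\le k-1.$$
Its *end pair* is $\{s,t\}$. Its *support* is $(V(P)\cup V(Q))\setminus\{u,v\}$, which has at most $k-1$ vertices.

**Lemma 6.** *Suppose that $H\supseteq K$ contains, as edges, the end pairs of $f+1$ witnesses for $e$ with pairwise disjoint supports. Repeated end pairs and repeated witnesses with empty support are allowed. Then $H$ protects $e$.*

*Proof.* A set $F\subseteq V\setminus\{u,v\}$ of at most $f$ faults misses the support of one witness $(P,Q)$. The walk formed by $P$, $e$ and $Q$ shows that $\operatorname{dist}_{G-F}(s,t)\le k\,w(e)$. In $H-F$, follow $P$, then the edge $st$, then $Q$ in reverse. The total weight is at most $(k-1)w(e)+k\,w(e)$. ∎

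For $F\subseteq V\setminus\{u,v\}$, let $\Psi_e(F)$ be the set of end pairs of those witnesses whose supports avoid $F$. Breadth-first searches from $u$ and $v$ in $K_{\prec e}-F$ compute this set, together with a witness for each of its pairs.

We will maintain nonnegative *masses* $x_{st}$ on unordered pairs of distinct vertices. Write $x(\Psi)$ for the total mass of a set $\Psi$ of pairs.

**Lemma 7 (packing test).** *Given $e=uv$ and $x$, in polynomial time one can do one of the following:*

- **(i)** *certify that $x(\Psi_e(F))\ge f$ for every $F\subseteq V\setminus\{u,v\}$ with $|F|\le kf$;*
- **(ii)** *find $F\subseteq V\setminus\{u,v\}$ with $|F|\le2k(k-1)f$ and $x(\Psi_e(F))\le2f$.*

*Proof.* Give each pair $\{s,t\}$ capacity $x_{st}$, and each vertex other than $u,v$ capacity $1/k$. We assign values to witnesses. A witness uses its value from the capacity of its end pair and from the capacity of each vertex in its support.

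While there is a witness whose end pair and support vertices are all unsaturated, assign it the largest feasible value. Each step saturates a pair or a vertex, so there are at most $n^2$ steps. Let $Y$ be the total value assigned.

Suppose $Y\ge2f$. The witnesses whose supports meet a given set of at most $kf$ vertices have total value at most $f$. The remaining witnesses have total value at least $f$, so their end pairs have total mass at least $f$. This is (i).

Suppose $Y<2f$, and let $F$ be the set of saturated vertices. Then $|F|/k\le(k-1)Y$. Every pair in $\Psi_e(F)$ is saturated, so $x(\Psi_e(F))\le Y$. This is (ii). ∎

### 5.2 A fractional emulator

Start with $K=\emptyset$ and $x=0$. Maintain the split graph $\widehat K$ with parameter $b$. Process the edges $e\in R$ in order, as follows.

1. Run the path test on $K$. If it certifies protection, move to the next edge. Otherwise, let $F'$ be the set it returns.
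2. Run the packing test. In case (i), call $e$ *deferred* and move to the next edge. Otherwise, let $F''$ be the set it returns.
3. Add $e$ to $K$, and set $F_e=F'\cup F''$.
4. For every $\{s,t\}\in\Psi_e(F_e)$, multiply $x_{st}$ by $1+1/f$.
5. Let $\hat u,\hat v$ be the ends of $e$ in $\widehat K$. Consider every pair of walks in $\widehat K-e$ that start at $\hat u$ and $\hat v$ respectively, have total length $\ell\le k-1$, and end at copies of distinct vertices $s,t$. For each such pair of walks, add a *deposit* of $k^{-2}b^{-\ell}$ to $x_{st}$.

In step 3 we have $|F_e|\le(2k-2)f+2k(k-1)f\le g$.

The deposits in step 5 can be computed from powers of the adjacency matrix. All masses are multiples of $1/(k^2b^{k-1}f^{|K|})$, and (5) below bounds their size. So they have polynomial bit length, and the procedure runs in polynomial time.

Let $X$ be the total mass. Step 4 increases $X$ by at most $2$, because $\Psi_e(F_e)\subseteq\Psi_e(F'')$. In step 5 there are at most $(\ell+1)b^\ell$ pairs of walks of total length $\ell$, so the deposits total at most $k^{-2}\sum_{\ell=0}^{k-1}(\ell+1)\le1$. Hence, at all times,
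$$X\le3|K|.\tag{5}$$

**Lemma 8.** *The procedure ends with $|K|<nb$.*

*Proof.* Suppose not. Consider the moment just after the $m$-th edge of $K$ has been fully processed, where $m=nb$. We verify the hypotheses of Lemma 4. Step 1 of the procedure guarantees (H1).

For each pair $\{s,t\}$, consider the edges $e\in K$ with $\{s,t\}\in\Psi_e(F_e)$. Let $\Lambda(s,t)$ consist of the latest $T$ of these edges, or all of them if there are fewer than $T$.

Let $\pi$ be an exceptional path with top $e$, joining copies of $s$ and $t$. When $e$ was added, the two parts of $\pi-e$ produced a deposit of $k^{-2}b^{1-|\pi|}$ on $\{s,t\}$. Distinct undirected paths produce distinct deposits.

Since $\pi$ avoids $F_e$, we have $\{s,t\}\in\Psi_e(F_e)$. Since $e\notin\Lambda(s,t)$, at least $T$ later edges each multiplied $x_{st}$ by $1+1/f$. So this deposit has grown by a factor of at least $(1+1/f)^{Lf}\ge2^L$. By (5),
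$$2^Lk^{-2}\sum_{\pi\text{ exceptional}}b^{1-|\pi|}\le X\le3m.$$
By the choice of $L$, this gives (H2). The conclusion of Lemma 4 now contradicts the choice of $b$. ∎

### 5.3 Rounding

The graph $K$ protects every edge of $R$ that was not deferred. Let $x$ now denote the final masses, so that $X\le3nb$. Masses never decrease. Hence every deferred edge $e=uv$ satisfies
$$x(\Psi_e(F))\ge f\qquad\text{for all }F\subseteq V\setminus\{u,v\}\text{ with }|F|\le kf.\tag{6}$$

We construct a set $M$ of emulator edges, initially empty. Each deferred edge $e$ maintains a sequence of $c_e$ witnesses whose supports are pairwise disjoint and whose end pairs lie in $M$. Initially $c_e=0$. Let $I_e$ be the union of these supports. Call $e$ *active* while $c_e\le f$, and define
$$\Phi=\sum_{e\text{ active}}2^{f-c_e}.$$

In each round, we choose a pair $\{s,t\}$ and put it in $M$. The same pair may be chosen in several rounds. Every active edge $e$ with $\{s,t\}\in\Psi_e(I_e)$ then appends one witness that has this end pair and whose support avoids $I_e$. This reduces its contribution to $\Phi$ by at least half.

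Suppose the pair were chosen at random with probability $x_{st}/X$. Each active edge has $|I_e|\le kf$. By (6), it would gain a witness with probability at least $f/X\ge f/(3nb)$. So some pair multiplies $\Phi$ by at most $1-f/(6nb)$. We find such a pair by trying all pairs.

Since $f\ge k^2$, we have $k\ln f\le\sqrt f\ln f\le f$. So initially
$$\Phi\le2^f|R|\le2^ff^knb\le\exp(2f)\,nb.$$
Run $12nb$ rounds, stopping early if no edge is active. Afterwards $\Phi\le nb$. Each active edge contributes at least $1$ to $\Phi$, so the set $D$ of edges still active has size at most $nb$.

Output
$$H=H_0\cup K\cup M\cup D.$$

The edges outside $R$ are protected by $H_0$, and the nondeferred edges of $R$ are protected by $K$. Each deferred edge either lies in $D$ or is protected by Lemma 6. So $H$ is an $f$-VFT $(2k-1)$-emulator.

Its size is at most $|H_0|+14nb=O(nb)$, and every step is deterministic and takes polynomial time. Together with (4), this proves Theorem 1. ∎

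## 6. Edge fault-tolerant spanners: proof of Theorem 2

The hypothesis of the next lemma is a form of the strong blocking sets of [BDR22]. The way the lists are obtained from it also follows that paper.

**Lemma 9.** *Let $k\ge3$ and $g\ge1$ be integers, and let $H$ be a simple edge-ordered graph on $n$ vertices. Suppose that each edge $e=uv$ has a set $B_e$ of at most $g$ earlier edges, such that every $u$–$v$ walk in $H_{\prec e}$ of length at most $2k-1$ uses an edge of $B_e$. Then*
$$|H|=O(k^{3/2}g^\alpha n^{1+1/k}+kgn).$$

*Proof.* Let $b=\lfloor|H|/(2n)\rfloor$. We may assume $b\ge1$. At least half of the edges lie in at most $2g$ of the sets $B_e$. Let $K$ consist of exactly $nb$ such edges.

For $e\in K$, form $F_e$ by choosing from each edge of $B_e$ an end that is not an end of $e$. This is possible because $H$ is simple. Then (H1) holds. Moreover, a path that avoids $F_e$ uses no edge of $B_e$.

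Let $\Lambda(s,t)$ be the set of edges $e$ that are the top of some $s$–$t$ path in $K$ that has length at most $k$ and avoids $F_e$. With these lists there are no exceptional paths, so (H2) holds.

To bound a nonempty list, let $e_0$ be its earliest member, with corresponding path $P_0$. Let $e$ be any other member, with corresponding path $P$. The two parts of $P-e$, joined by $P_0$, form a walk between the ends of $e$. This walk has at most $2k-1$ edges, all earlier than $e$, so it uses an edge of $B_e$. That edge is not on $P$, so it is on $P_0$.

Each of the at most $k$ edges of $P_0$ lies in at most $2g$ sets $B_e$. Thus $|\Lambda(s,t)|\le1+2kg\le3kg$. Lemma 4 with $T=3kg$ gives
$$b=O(kg+k^{3/2}g^\alpha n^{1/k}).\qquad∎$$

*Proof of Theorem 2.* Run the fault-tolerant greedy algorithm of [BDPW18]. It processes the edges in order, and adds $e=uv$ to $H$ if some set $B_e$ of at most $f$ current edges satisfies
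$$\operatorname{dist}_{H-B_e}(u,v)>(2k-1)w(e).$$
Every omitted edge has a short enough detour under any $f$ edge faults, so the output is an $f$-EFT $(2k-1)$-spanner. The output satisfies the hypothesis of Lemma 9 with $g=f$. This gives the first bound.

For polynomial time, use the edge version of the path test, as in [DR20, BDR22]. Greedily collect edge-disjoint $u$–$v$ paths of length at most $2k-1$ in the current graph $H$. If $f+1$ paths are found, one survives any $f$ edge faults, and we omit $e$. Otherwise, add $e$, and let $B_e$ be the set of edges on the paths found. Lemma 9 applies with $g=2kf$. Since $\alpha<1/2$, it gives $O(k^2f^\alpha n^{1+1/k}+k^2fn)$ edges. ∎
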